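\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\ga}{\mathfrak{a}}
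\newcommand{\Xo}{X^{\circ}}
\newcommand{\dlog}{d\log}
\newcommand{\fun}{\longrightarrow}

\title[Manin's conjecture for split linear groups]{Manin's conjecture for compactifications of split linear algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture for the anticanonical height, with Peyre's constant and equidistribution, on every smooth projective bi-equivariant compactification of a split connected linear algebraic group over a number field. We also prove it on every smooth projective variety in which a unipotent group has a dense orbit. Both results come from a theorem on dense orbits of split solvable groups. The proof averages over pieces of unipotent orbits near the boundary, one large prime at a time, and uses the cancellation of an additive character on these pieces.
\end{abstract}

\subjclass{Primary 11G50; Secondary 14G05, 14M27, 11L07}
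\keywords{Manin's conjecture, equivariant compactification, additive character}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $F$, with Picard number $\rho$ and big anticanonical class, and let $H$ be an anticanonical height. Manin's conjecture \cite{FMT}, as refined by Peyre \cite{Peyre}, describes the distribution of rational points of bounded height. When $X$ is $F$-rational, which is the only case that occurs here, it predicts that
\begin{equation}\label{manin}
\sum_{x \in Y(F),\ H(x) \leq B} \Phi(x) = \Big( \alpha(X) \int_{X(\A)} \Phi \, d\tau + o(1) \Big) B (\log B)^{\rho - 1}
\end{equation}
for every continuous function $\Phi$ on $X(\A)$. Here $\tau$ is the Tamagawa measure, $\alpha(X)$ is Peyre's cone constant, and $Y(F)$ is what remains of $X(F)$ after an exceptional set is removed. If a linear algebraic group acts on $X$ with a dense orbit then the natural candidate for $Y$ is that orbit. In this paper we prove the following.

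\begin{thm}\label{main}
Let $Y$ be a dense open subset of a smooth projective variety $X$ over $F$. Formula \eqref{manin} holds, for every anticanonical height, in each of the following cases.
\begin{enumerate}[\upshape(a)]
\item $Y$ is a connected linear algebraic group with a split maximal torus, and its left and right translation actions extend to $X$.
\item $Y$ is the orbit of a rational point under a unipotent group acting on $X$.
\item $Y$ is the orbit of a rational point under a split connected solvable group acting on $X$, the stabilizer is connected, and $X \smallsetminus Y$ has strict normal crossings over $\overline F$.
\end{enumerate}
If the hypothesis on $X \smallsetminus Y$ in \textup{(c)} is dropped then the number of points of height at most $B$ in $Y(F)$ is still $\asymp B (\log B)^{\rho - 1}$.
\end{thm}

For bi-equivariant compactifications the conjecture has so far been proved one class of groups at a time: for tori by Batyrev and Tschinkel \cite{BT}, for vector groups by Chambert-Loir and Tschinkel \cite{CLT}, for unipotent groups by Shalika and Tschinkel \cite{ShT}, and for wonderful compactifications of adjoint semisimple groups by Shalika, Takloo-Bighash and Tschinkel \cite{STT} and by Gorodnik, Maucourant and Oh \cite{GMO}. Among the other homogeneous cases are flag varieties \cite{FMT}, toric bundles over them \cite{StT}, certain homogeneous spaces of semisimple groups \cite{GO}, and certain spherical varieties \cite{BBDG}. Tanimoto and Tschinkel \cite{TT} treat one-sided compactifications of $\Ga \rtimes \Gm$ under conditions on the boundary. To our knowledge, (a) was open for general reductive groups and for general solvable groups, and (b) was open for general one-sided compactifications of nonabelian unipotent groups. Case (b) includes all smooth Schubert varieties and all Bott--Samelson varieties of split groups.

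The difficulty with a one-sided action is that the height is invariant under a compact open subgroup on one side only. The terms of its spectral expansion then cease to be Euler products. We get around this with an argument that resembles Yin's treatment \cite[\S\S3--4]{Yin} of the Fourier transform in the Hrushovski--Kazhdan theory \cite{HK}. There an exponential integral is evaluated in two moves. The integrand is first replaced by its average over a disc that varies with the point. The character is then seen to cancel on each disc whose dual does not contain the frequency. Since the discs are defined geometrically, one computation serves for almost all completions of $F$. We make two similar moves, with the discs replaced by pieces of unipotent orbits that lie close to a boundary divisor. We carry them out directly over the completions, so no model theory is needed.

Let $U \rtimes T$ be a split solvable group with a dense orbit in $X$. The proof has three steps.
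\begin{enumerate}[{Step} 1.]
\item We replace the rational points of each $U$-orbit by its adelic volume. The analogue of \eqref{manin} for the resulting measure reduces to counting ideals.
\item We show that this measure becomes equidistributed on the compact space $U(\A)/U(F)$. A typical point of large height is close to a given boundary divisor at some large prime. Averaging at that prime makes a test function with a nontrivial central character small in the mean. The absolute value of the average has trivial central character, and so can be handled by induction.
\item A smoothing argument turns this equidistribution into \eqref{manin}.
\end{enumerate}

Section~\ref{sec:prelim} fixes the setting and introduces a condition on the boundary, the pole condition, that makes Step~2 work. Sections~\ref{sec:orbits} and~\ref{sec:char} contain Steps~1 and~2. Section~\ref{sec:points} contains Step~3 and verifies the pole condition in the three cases of Theorem~\ref{main}. Four auxiliary lemmas are postponed to Section~\ref{sec:tech}, which uses only Section~\ref{sec:prelim} and Notation~\ref{nota:gamma}.

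We obtain no error term, and we treat only the anticanonical height and only split groups. In these respects several of the papers cited above go further for the varieties they consider. Some hypothesis on the stabilizer is needed, since on the Hilbert scheme of two points in the plane a dense thin set must be removed \cite{LR}.

Several ingredients come from elsewhere. The local volume estimates in Step~1 are of the kind developed in \cite{BT, CLT2}. Induction on central characters goes back to work of Parry \cite{Parry} on nilmanifolds. Gaining cancellation from one of many prime factors is a device of Hooley \cite{Hooley} and K\'atai \cite{Katai}. Lemma~\ref{lem:coeff} is a version, uniform in the prime, of the decay theorem of Howe and Moore \cite{HM}. The smoothing in Step~3 is that of \cite{DRS, EM}, used adelically in \cite{GMO, GO}.

\section{Preliminaries}\label{sec:prelim}

\begin{nota}
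Let $\A$ be the adele ring of $F$ and $\psi = \prod_v \psi_v$ a nontrivial character of $\A/F$. Each $F_v$ carries the self-dual Haar measure. For a prime $\gp$ we write $\OO_\gp$ for the valuation ring, $\varpi$ for a uniformizer, and $q$ for the size of the residue field. We fix integral models of all objects away from finitely many primes. Constants implied in estimates do not depend on $\gp$. For almost all $\gp$,
\begin{equation}\label{disc}
\int_{\OO_\gp} \psi_\gp(ab) \, da = \begin{cases} 1, & b \in \OO_\gp, \\ 0, & b \notin \OO_\gp. \end{cases}
\end{equation}
For a unipotent $F$-group $V$, the compact space $[V] = V(\A)/V(F)$ has Tamagawa volume $1$.
\end{nota}

\begin{conv}\label{conv}
Throughout, $X$ is a smooth projective variety of dimension $n \geq 1$. The group $G = U \rtimes T$, with $U$ unipotent and $T$ a split torus, acts on $X$ with a dense orbit $\Xo = G x_0$, where $x_0 \in X(F)$ has connected stabilizer. The image of the stabilizer in $T$ is a subtorus. Replacing $T$ by a complementary subtorus does not change $\Xo$. So \emph{we assume that the stabilizers of the points of $\Xo$ lie in $U$}, and we denote them by $U_x$.

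Let $r = \dim T$ and $d = n - r$. There is an equivariant map
\[
t = (t_1, \ldots, t_r) : \Xo \fun T = \Gm^r, \qquad t(x_0) = 1,
\]
whose fibers $X_s$ are the $U$-orbits. A character $\chi$ of $T$ is regarded as a function on $\Xo$ through $t$. The quotient $U/U_{x_0}$ is an affine space and $U \fun U/U_{x_0}$ has a section. Hence $\Xo \cong T \times \mathbf{A}^d$, and there is a morphism $u : \Xo \fun U$ with $x = u(x) t(x) x_0$.
\end{conv}

Since $\Xo$ is affine, the boundary $X \smallsetminus \Xo$ is a union of prime divisors $D_i$, $i \in I$. Let $F_i$ be the field of constants of $D_i$. Define $v_i \in X_*(T)$ by $\ord_{D_i} \chi = \langle \chi, v_i \rangle$. The description of $\Xo$ gives an exact sequence of Galois modules
\begin{equation}\label{pic}
0 \fun X^*(T) \fun \bigoplus_{i \in I} \Z[\Hom_F(F_i, \overline F)] \fun \Pic X_{\overline F} \fun 0.
\end{equation}
Thus $\Pic X = \Z^I / X^*(T)$ and $\rho = |I| - r$. As $X$ is $F$-rational, $\Pic X_{\overline F}$ is torsion-free and $H^1(F, \Pic X_{\overline F}) = 0$; see \cite[Appendix 2.A]{CTS}. In particular the $v_i$ generate $X_*(T)$. Every nonempty complete linear system has a $G$-fixed rational point, so the $D_i$ generate the effective cone.

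\begin{lem}
There is a section $\sigma$ of $-K_X$ that is an eigenvector for $G$ and has divisor $\sum_i \kappa_i D_i$ with all $\kappa_i \geq 1$.
\end{lem}
\begin{proof}
Take the wedge products of $r$ vector fields from $\Lie T$ and $d$ vector fields from $\Lie U$. They span a nonzero $G$-submodule of $H^0(X, -K_X)$, and we let $\sigma$ be an eigenvector in it. Its zero locus is $G$-stable and hence misses $\Xo$. It contains each $D_i$ because the vector fields are tangent to $D_i$.
\end{proof}

The form $\omega = \sigma^{-1}$ on $\Xo$ is $U$-invariant. Dividing it by $\dlog t_1 \wedge \dots \wedge \dlog t_r$ gives a $U$-invariant gauge form $\omega_s$ on each $X_s$.

\begin{defn}
Fix continuous metrics $\| \cdot \|_v$ on $-K_X$ that come from a model for almost all $v$. On $\Xo(\A)$ put $H_v = \|\sigma\|_v^{-1}$ and $H = \prod_v H_v$. On $X(F_v)$ put $\tau_v = H_v^{-1} |\omega|_v$. By \eqref{pic}, the Artin $L$-function of $\Pic X_{\overline F}$ is $L(s) = \zeta_F(s)^{-r} \prod_i \zeta_{F_i}(s)$. The \emph{Tamagawa measure} is
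\[
\tau = \lim_{s \to 1} (s-1)^\rho L(s) \prod_v L_v(1)^{-1} \tau_v,
\]
where $L_v = 1$ for infinite $v$. Let
\[
\Lambda : \R^I \fun X_*(T)_\R \times \R, \qquad \Lambda(l) = \Big( \sum_i l_i v_i, \sum_i l_i \kappa_i \Big),
\]
and let $P = \Lambda^{-1}(0, 1) \cap \R_{\geq 0}^I$. The constant $\alpha(X)$ is the volume of $P$ for the quotient of the Lebesgue measures on the source and target of $\Lambda$.
\end{defn}

The degrees of the $D_i$ in a projective embedding give, after scaling, a point of $P$ with all $l_i > 0$. So $\Lambda$ is surjective, $P$ has dimension $\rho - 1$, and $\alpha(X) > 0$. The cone over $P$ is the dual of the effective cone, and the integral of $\exp(-\sum_i l_i \kappa_i)$ over it is $(\rho - 1)! \, \alpha(X)$. So $\alpha(X)$ is Peyre's constant.

The ratio $H_v(gx)/H_v(x)$ extends to a continuous positive function on $G(F_v) \times X(F_v)$. For almost all $\gp$ it equals $1$ when $g \in G(\OO_\gp)$. Since $X(\A)$ is compact, we have:

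\begin{lem}\label{lem:round}
The ratio $H(gx)/H(x)$ is bounded above and away from zero, uniformly in $x$, for $g$ in a compact subset of $G(\A)$. If $\Phi > 0$ is continuous on $X(\A)$ then $H(gx)/H(x)$ and $\Phi(gx)/\Phi(x)$ tend to $1$, uniformly in $x$, as $g \to 1$.
\end{lem}

\begin{defn}\label{defn:pole}
Let $\ell : U \fun \Ga$ be a nonzero homomorphism over $F$ that vanishes on all $U_x$, $x \in \Xo$. The associated \emph{additive function} on $\Xo$ is $f(x) = \ell(u(x))$. It satisfies
\[
f(gx) = f(x) + \ell(g), \qquad g \in U.
\]
We say that $f$ has \emph{weight} $\chi$ if $\ell(aga^{-1}) = \chi(a) \ell(g)$ for all $a \in T$. In that case $f(ax) = \chi(a) f(x)$. Every additive function is a sum of additive functions of distinct weights.

The \emph{pole condition} states that, for every additive function $f$ of some weight $\chi$, there is a component $D$ of the boundary over $\overline F$ along which $f - c\chi$ has a pole for every $c \in \overline F$.
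\end{defn}

\begin{exam}
The condition can fail. Let the affine group of the line act diagonally on $\mathbf P^1 \times \mathbf P^1$, with coordinates $x$, $y$ and base point $(0, -1)$. Then $t = x - y$ and $f = x$ has weight $t$. Its only pole is along $x = \infty$, where $f - t$ is regular. Here the three boundary curves pass through one point.
\end{exam}

\section{Integration along unipotent orbits}\label{sec:orbits}

\begin{defn}
Let $\mathcal X \subset \Xo(\A)$ be the disjoint union of the sets $X_s(\A)$, $s \in T(F)$. Let $m$ be the measure on $\mathcal X$ that equals $\prod_v |\omega_s|_v$ on $X_s(\A)$. Let $m_B$ be its restriction to $\{H \leq B\}$, divided by $B (\log B)^{\rho - 1}$.
\end{defn}

\begin{nota}\label{nota:gamma}
Let $S$ be a sufficiently large finite set of places, including the infinite ones. Put
\[
\Gamma = \Big( T(\A) \Big/ T(F) \prod_{\gp \notin S} T(\OO_\gp) \Big) \times \R,
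\]
written additively, and let $h$ be the last coordinate. Using the positive reals, embedded diagonally at the infinite places, we write $\Gamma = \Gamma^1 \times X_*(T)_\R \times \R$ with $\Gamma^1$ compact. The middle coordinate $y$ of $s \in T(\A)$ is given by $\langle \chi, y \rangle = -\log |\chi(s)|$. Let $d\gamma$ be the product of the probability Haar measure on $\Gamma^1$ and Lebesgue measure.

An ideal $\ga$ of $F_i$ prime to $S$, of absolute norm $|\ga|$, determines the element
\[
\gamma_i(\ga) = \big( v_i(N_{F_i/F} \ga), \ \kappa_i \log |\ga| \big) \in \Gamma.
\]
Let $\lambda$ be the convolution over $i \in I$ of the measures $\sum_\ga |\ga|^{-1} \delta_{\gamma_i(\ga)}$. Let $R$ be the product of the residues at $1$ of the partial zeta functions $\zeta^S_{F_i}$.
\end{nota}

\begin{prop}\label{prop:volume}
For every continuous function $\Phi$ on $X(\A)$,
\[
\lim_{B \to \infty} \int \Phi \, dm_B = \alpha(X) \int \Phi \, d\tau.
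\]
\end{prop}
\begin{proof}
We may assume that $\Phi > 0$ and that it depends only on the places in $S$. Let $\zeta_\gp = (1 - q^{-1})^{-1}$, and $\zeta_v = 1$ for infinite $v$. Put $\mu = \prod_v \zeta_v^r |\omega|_v$ on $\Xo(\A)$, and let $ds$ be the analogous Haar measure on $T(\A)$. By Tate's volume formula, $ds \, dh = (\Res_{1} \zeta_F)^r d\gamma$. Let $M$ be the image of $\Phi H^{-1} \mu$ in $\Gamma$ under $(t, \log H)$. It is the convolution of a finite measure $M_S$, coming from the places in $S$, with the images $M_\gp$ of $\zeta_\gp^r \tau_\gp$ for $\gp \notin S$.

We compute $M_\gp$. Each residue class of $X(F_\gp)$ has $\tau_\gp$-measure $q^{-n}$. The points that reduce into $\Xo$ contribute exactly $\delta_0$. All other points have $h \geq \log q$. Consider those that meet the boundary transversally at a smooth point lying on $D_i$. They map to $(v_i(\varpi), \kappa_i \log q)$. By the Lang--Weil estimate \cite{LW} their mass is $n_i(\gp)/q + O(q^{-3/2})$, where $n_i(\gp)$ is the number of primes of $F_i$ of degree one over $\gp$. The remaining points have mass $O(q^{-2})$. Therefore the signed measure
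\[
\epsilon_\gp = M_\gp * \mathop{\mbox{\Large$*$}}_{i \in I,\ \mathfrak P \mid \gp} \big( \delta_0 - |\mathfrak P|^{-1} \delta_{\gamma_i(\mathfrak P)} \big),
\]
where $\mathfrak P$ runs over primes of $F_i$, differs from $\delta_0$ by a measure of total variation $O(q^{-3/2})$ supported in $h \geq \log q$. It follows that $M = \epsilon * \lambda$, where $\epsilon$ is the convolution of $M_S$ with all the $\epsilon_\gp$. This is a finite signed measure, $h$ is bounded below on its support, and by the definition of $\tau$,
\[
R \, \epsilon(\Gamma) = (\Res_1 \zeta_F)^r \int \Phi \, d\tau.
\]
Let $\Psi \in C_c(\Gamma)$. Lemma~\ref{lem:ideals} and dominated convergence give
\begin{equation}\label{local}
\lim_{L \to \infty} L^{1 - \rho} \int \Psi(s, h - L) \, dM = \alpha(X) \int \Phi \, d\tau \int \Psi \, ds \, dh.
\end{equation}
The same lemma bounds the integral on the left by $O((1 + \max(L, 0))^{\rho - 1})$ for all real $L$. So \eqref{local} extends to $\Psi(s, h) = \Psi_0(s) e^h \mathbf 1_{h \leq 0}$, where $\Psi_0$ is continuous with compact support. Take $\Psi_0(s) = \sum_{\gamma \in T(F)} b(s\gamma)$, where $b \in C_c(T(\A))$ is nonnegative, has integral $1$, and is invariant under $T(\OO_\gp)$ for $\gp \notin S$. With $L = \log B$ we obtain
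\begin{equation}\label{smoothed}
\int_{H \leq B} \Phi(x) \Psi_0(t(x)) \, d\mu \sim \alpha(X) \int \Phi \, d\tau \cdot B (\log B)^{\rho - 1}.
\end{equation}

The left side of \eqref{smoothed} equals
\[
\int_{T(\A)} b(a) \sum_{s \in T(F)} \Big( \int_{X_{as}(\A),\ H \leq B} \Phi \, |\omega_{as}| \Big) da.
\]
The element $a$ maps $X_s(\A)$ onto $X_{as}(\A)$ and multiplies the measure by $|\chi(a)|$ for a fixed character $\chi$. Let $\eta > 0$. If the support of $b$ is small enough then, by Lemma~\ref{lem:round}, this expression lies between the two quantities $e^{\pm \eta} \int_{H \leq e^{\pm \eta} B} \Phi \, dm$. We may enlarge $S$ to accommodate such a $b$. Letting $\eta \to 0$ finishes the proof.
\end{proof}

To compare $m$ with the counting measure we transfer functions from $[U]$ to $\mathcal X$. For $s \in T(F)$, the group $U(F)$ is transitive on $X_s(F)$ and $U(\A)$ is transitive on $X_s(\A)$, because the stabilizers are unipotent.

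\begin{defn}
Let $\phi$ be a continuous function on $[U]$. For $x \in \Xo(F)$ and $g \in U(\A)$ put
\[
\phi^\flat(gx) = \int_{[U_x]} \phi(gg') \, dg'.
\]
This depends only on the point $gx \in \mathcal X$.
\end{defn}

Clearly $1^\flat = 1$ and $|\phi^\flat| \leq |\phi|^\flat$. Also,
\begin{equation}\label{equiv}
\phi^\flat(gx) = \big( \phi(g \, \cdot) \big)^\flat(x), \qquad g \in U(\A),\ x \in \mathcal X.
\end{equation}
By the product formula, the measure $m$ on $X_s(\A)$ is the quotient of the Tamagawa measures on $U(\A)$ and $U_x(\A)$. Unfolding on each orbit, we get, for measurable $\Theta \geq 0$ on $\mathcal X$ and $\phi \geq 0$,
\begin{equation}\label{unfold}
\int_{[U]} \phi(g) \sum_{x \in \Xo(F)} \Theta(gx) \, dg = \int_{\mathcal X} \Theta \, \phi^\flat \, dm.
\end{equation}

\section{Averaging with an additive character}\label{sec:char}

In this section we assume the pole condition. We first construct the sets over which we shall average. For a compact open set $\Omega \subset \Xo(F_\gp)$ and $x \in \Omega$, let $\Omega(x) = \Omega \cap X_{t(x)}(F_\gp)$, equipped with the probability measure proportional to $|\omega_{t(x)}|$.

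\begin{lem}\label{lem:osc}
Let $f$ be an additive function. There are a set $\mathcal P$ of primes with $\sum_{\mathcal P} q^{-1} = \infty$ and compact open sets $\Omega_\gp \subset \Xo(F_\gp)$, $\gp \in \mathcal P$, such that
\begin{itemize}
\item $H_\gp$ is constant on $\Omega_\gp$ and $\tau_\gp(\Omega_\gp) \gg q^{-1}$,
\item if $E(x, a)$ denotes the average of $\psi_\gp(af)$ over $\Omega_\gp(x)$ then, uniformly in $a \in \OO_\gp^\times$, the $\tau_\gp$-mean of $|E(x, a)|$ over $x \in \Omega_\gp$ is $O(q^{-1/2})$.
\end{itemize}
\end{lem}
\begin{proof}
Take $D$ and $g = f - f_0(t)$ as in Lemma~\ref{lem:initial}. They are defined over a finite extension $F'$ of $F$. Since $f_0(t)$ is constant on $\Omega_\gp(x)$, we may replace $f$ by $g$.

Choose an affine open set $X_1 \subset X_{F'}$ that meets $D$ and no other boundary component, and on which $D$ is smooth and has an equation $y = 0$. Write $t_j = y^{e_j} t_j'$ and $g = y^{-k} g'$, where the $t_j'$ are units, $g'$ is regular, and $k = -\ord_D g \geq 1$. Let $w$ be the coordinate on $\Gm$. By Lemma~\ref{lem:initial}, the map
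\[
\beta = (w^{e_1} t_1', \ldots, w^{e_r} t_r', \ w^{-k} g') : (D \cap X_1) \times \Gm \fun T \times \mathbf A^1
\]
is dominant. So on some dense open subset $W$ it is the first part of an \'etale map $W \fun T \times \mathbf A^1 \times \mathbf A^{d-1}$.

Let $\mathcal P$ consist of the primes that split completely in $F'$, with finitely many omitted, and fix embeddings $F' \subset F_\gp$. Let $\mathcal Y$ be the $\OO_\gp$-scheme defined by $y = \varpi w$ in $X_1 \times \Gm$, with the complement of $W$ removed from its special fiber. It is smooth, with special fiber $W$. Put $\Omega_\gp = \mathcal Y(\OO_\gp) \subset \Xo(F_\gp)$. Let $\nu$ be the canonical measure on $\mathcal Y(\OO_\gp)$, which gives each residue class mass $q^{-n}$. On $\Omega_\gp$ we have $\tau_\gp = q^{-1} \nu$ and $H_\gp = q^{\ord_D \sigma}$. As $W$ is geometrically irreducible, $\nu(\Omega_\gp) \to 1$. This proves the first assertion.

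The formula for $\beta$ also defines a morphism $\mathcal Y \fun T \times \mathbf A^1$, smooth along the special fiber. On $\Omega_\gp$ it is given by $(\varpi^{-e_1} t_1, \ldots, \varpi^{-e_r} t_r, \varpi^k g)$. So the sets $\Omega_\gp(x)$ are the fibers $\mathcal Y_s(\OO_\gp)$, $s \in T(\OO_\gp)$, and their measures are proportional to the canonical measures $\nu_s$. It remains to show, uniformly in $s$ and $a$, that
\[
\int_{\mathcal Y_s(\OO_\gp)} \psi_\gp(ag) \, d\nu_s = O(q^{-1/2}).
\]

Suppose that $k \geq 2$. On each residue class of $\mathcal Y_s$, the function $\varpi^k g$ is uniformly distributed in a coset of $\varpi \OO_\gp$. The integral therefore vanishes by \eqref{disc}.

Suppose that $k = 1$. The integral is then $q^{-d}$ times the sum of a nontrivial additive character of $w^{-1} g'$ over the $\mathbb F_q$-points of a fiber of $W \fun T$. Fix the last $d - 1$ \'etale coordinates. This cuts the fiber into $q^{d-1}$ smooth curves of bounded degree, on each of which $w^{-1} g'$ is an \'etale map of bounded degree to $\mathbf A^1$. Once the characteristic exceeds this degree, Weil's bound \cite{Bombieri} shows that the sum over each curve is $O(q^{1/2})$.
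\end{proof}

\begin{defn}
Let $N$ be a normal $F$-subgroup of $U$ such that the center $Z$ of $U/N$ is one-dimensional, and identify $Z$ with $\Ga$. A continuous function $\phi$ on $[U/N]$ is \emph{primitive} if it is invariant under $U(\OO_\gp)$ for almost all $\gp$ and there is a $\xi \in F^\times$ with
\[
\phi(zg) = \psi(\xi z) \phi(g), \qquad z \in Z(\A).
\]
We regard functions on $[U/N]$ as functions on $[U]$.
\end{defn}

\begin{prop}[Averaging formula]\label{prop:average}
Let $\phi$ be primitive with $|\phi| \leq 1$. There are a set $\mathcal P$ of primes, compact open sets $\Omega_\gp \subset \Xo(F_\gp)$ with $\sum_{\mathcal P} \tau_\gp(\Omega_\gp) = \infty$, and locally constant families $(\phi_x)_{x \in \Omega_\gp}$ of continuous functions on $[U/N]$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item Each $|\phi_x|$ is invariant under $Z(\A)$.
\item The $\tau_\gp$-mean of $\| \phi_x \|_2$ over $\Omega_\gp$ tends to $0$ as $q \to \infty$.
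\item For all $B$ and every continuous $\Phi$ on $X(\A)$ that does not depend on the component at $\gp$,
\[
\int_{x_\gp \in \Omega_\gp} \Phi \, \phi^\flat \, dm_B = \int_{x_\gp \in \Omega_\gp} \Phi(x) \, (\phi_{x_\gp})^\flat(x) \, dm_B.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Each $\phi_x$ will be an average of translates $\phi(g \, \cdot)$ with $g \in U(F_\gp)$, so (i) will be automatic. Let $c(g) = \langle \phi(g^{-1} \cdot), \phi \rangle$. By Lemma~\ref{lem:coeff}, there are numbers $\delta_\gp > 0$ tending to $0$ such that $|c(g)| \leq \delta_\gp$ whenever the image of $g$ lies outside $(U/N)(\OO_\gp) Z(F_\gp)$.

\emph{Case 1: some stabilizer $U_x$ is not contained in $N$.} The points $x$ with $\Lie U_x \not\subset \Lie N$ then form a dense open subset $X' \subset \Xo$. For each large $\gp$ choose a compact open set $\Omega_\gp \subset X'(F_\gp)$ with $\tau_\gp(\Omega_\gp) \geq 1/2$. Near a given point of $\Omega_\gp$ choose $\theta_x \in \Lie U_x \smallsetminus \Lie N$ depending continuously on $x$. Let $\phi_x$ be the average of $\phi(\exp(s\theta_x) \, \cdot)$ over $s \in \varpi^{-j} \OO_\gp$. For fixed $j$ this is locally constant in $x$, since $\phi$ is invariant under $U(\OO_\gp)$.

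Averaging over a compact group is an orthogonal projection. Hence $\|\phi_x\|_2^2$ is the average of $c(\exp(s\theta_x))$. If $\theta_x$ is central modulo $\Lie N$ then this vanishes for large $j$. Otherwise $|c(\exp(s\theta_x))| \leq \delta_\gp$ for all $s$ outside a bounded set, and so the average is at most $2\delta_\gp$ for large $j$. Partitioning $\Omega_\gp$ into finitely many small open sets, we obtain a family that satisfies (ii). Since $\exp(s\theta_x)$ fixes $x$, the two integrands in (iii) agree by \eqref{equiv}.

\emph{Case 2: all stabilizers are contained in $N$.} Choose a nonzero homomorphism $\ell : U/N \fun \Ga$. If $U/N = Z$, take the given identification. Let $f$ be the additive function of $\ell$, and take $\mathcal P$ and $\Omega_\gp$ from Lemma~\ref{lem:osc}.

The group $U(F_\gp)$ is an increasing union of compact open subgroups. Let $K$ be one that contains $u(\Omega_\gp)$. Each set $\Omega_\gp(x)$ then lies in a single $K$-orbit. For $x \in \Omega_\gp$, let $P_x$ be the Haar measure of $K$, restricted to $\{g \in K : gx \in \Omega_\gp\}$ and normalized to have mass $1$. It is locally constant in $x$, and its image under $g \mapsto gx$ is the probability measure on $\Omega_\gp(x)$. Put
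\[
\phi_x = \int \phi(g \, \cdot) \, dP_x(g).
\]
For $x \in \mathcal X$ with $x_\gp \in \Omega_\gp$, formula \eqref{equiv} shows that $(\phi_{x_\gp})^\flat(x)$ is the average of $\phi^\flat$ as the component at $\gp$ runs over $\Omega_\gp(x_\gp)$ and the other components stay fixed. The functions $\Phi$ and $H$ are constant under this variation, and $m$ is a product measure on each $X_s(\A)$. This proves (iii).

If $U/N = Z$ then $\phi$ is a multiple of $\psi(\xi \ell(\cdot))$. So $\|\phi_x\|_2 \leq |E(x, \xi)|$, and (ii) follows from Lemma~\ref{lem:osc}. If $U/N \neq Z$ then the commutator subgroup of $U/N$ is a nontrivial normal subgroup, hence contains $Z$, and so $\ell(Z) = 0$. We have
\[
\|\phi_x\|_2^2 = \iint c(g' g^{-1}) \, dP_x(g) \, dP_x(g').
\]
The integrand has absolute value at most $\delta_\gp$ unless
\[
\ell(g' g^{-1}) = f(g'x) - f(gx) \in \OO_\gp.
\]
By \eqref{disc}, this event has probability $\int_{\OO_\gp} |E(x, a)|^2 \, da$. Therefore
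\[
\|\phi_x\|_2^2 \leq \delta_\gp + q^{-1} + \int_{\OO_\gp^\times} |E(x, a)| \, da,
\]
and (ii) again follows from Lemma~\ref{lem:osc}.
\end{proof}

\begin{thm}\label{thm:equi}
For all continuous functions $\Phi$ on $X(\A)$ and $\phi$ on $[U]$,
\[
\lim_{B \to \infty} \int \Phi \, \phi^\flat \, dm_B = \alpha(X) \int \Phi \, d\tau \int_{[U]} \phi.
\]
\end{thm}
\begin{proof}
We prove this for all $\Phi$ and all $\phi$ on $[U/N]$, by descending induction on the dimension of the normal $F$-subgroup $N$. The case $N = U$ is Proposition~\ref{prop:volume}. That proposition also shows that the masses of the $m_B$ are bounded, so we may approximate $\Phi$ and $\phi$ uniformly.

Let $N \neq U$ and let $Z$ be the center of $U/N$. Expanding under the compact abelian group $[Z]$, we may assume that $\phi$ transforms by $\psi \circ \xi$ for a linear form $\xi$ on $Z$ defined over $F$. We may also assume that $\phi$ is invariant under $U(\OO_\gp)$ for almost all $\gp$. If $\ker \xi \neq 0$ then $\phi$ comes from a smaller quotient of $U$ and the inductive hypothesis applies. Otherwise $\phi$ is primitive and has integral $0$. Assume that $|\Phi| \leq 1$, $|\phi| \leq 1$, and that $\Phi$ depends only on a finite set $S$ of places.

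Let $\eta > 0$. By Proposition~\ref{prop:average}, we can choose primes $\gp_1, \ldots, \gp_k \in \mathcal P \smallsetminus S$ at which the mean in (ii) is at most $\eta$, and such that
\[
\prod_{j = 1}^k \Big( 1 - \frac{\tau_{\gp_j}(\Omega_{\gp_j})}{\tau_{\gp_j}(X(F_{\gp_j}))} \Big) \leq \eta.
\]
Let $A_j \subset X(\A)$ be the set of points for which $j$ is the least index with $x_{\gp_j} \in \Omega_{\gp_j}$. Let $A_0$ be the set of points with no such index. These sets are open and closed, and $\tau(A_0) \leq \eta \tau(X(\A))$. For $j \geq 1$, property (iii) gives
\[
\Big| \int_{A_j} \Phi \, \phi^\flat \, dm_B \Big| \leq \int_{A_j} |\phi_{x_{\gp_j}}|^\flat(x) \, dm_B.
\]
Split $A_j$ into finitely many open and closed sets on which $\phi_{x_{\gp_j}}$ is constant. By (i), the inductive hypothesis applies to each $|\phi_{x_{\gp_j}}|$. Since $\tau$ is a product measure, the right side tends to
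\[
\alpha(X) \int_{A_j} \| \phi_{x_{\gp_j}} \|_1 \, d\tau \leq \eta \, \alpha(X) \tau(A_j).
\]
On $A_0$ we use $|\phi^\flat| \leq 1$ and Proposition~\ref{prop:volume}. Altogether,
\[
\limsup_{B \to \infty} \Big| \int \Phi \, \phi^\flat \, dm_B \Big| \leq 2 \eta \, \alpha(X) \tau(X(\A)).
\]
As $\eta$ is arbitrary, the limit is $0$.
\end{proof}

\section{Rational points}\label{sec:points}

\begin{thm}\label{thm:count}
In the setting of Convention~\ref{conv}, the number of points of height at most $B$ in $\Xo(F)$ is $\asymp B (\log B)^{\rho - 1}$. If the pole condition holds then so does \eqref{manin}, with $Y = \Xo$.
\end{thm}
\begin{proof}
Let $\mathsf N_\Phi(B)$ be the left side of \eqref{manin} for $Y = \Xo$. Apply \eqref{unfold} with $\phi = 1$ and $\Theta = \mathbf 1_{H \leq B}$. A compact subset of $U(\A)$ maps onto $[U]$. So, by Lemma~\ref{lem:round}, there is a constant $C$ such that
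\[
\mathsf N_1(B/C) \leq m(\{H \leq B\}) \leq \mathsf N_1(CB).
\]
The first assertion now follows from Proposition~\ref{prop:volume}.

For the second, we may assume that $\Phi > 0$. Let $b \in C_c(U(\A))$ be nonnegative with integral $1$, and put $\phi(g) = \sum_{\gamma \in U(F)} b(g\gamma)$. By \eqref{unfold},
\[
\int_{H \leq B} \Phi \, \phi^\flat \, dm = \int_{U(\A)} b(g) \sum_{x \in \Xo(F),\ H(gx) \leq B} \Phi(gx) \, dg.
\]
Let $\eta > 0$. If $b$ is supported close enough to $1$ then, by Lemma~\ref{lem:round}, the right side lies between $e^{-\eta} \mathsf N_\Phi(e^{-\eta} B)$ and $e^{\eta} \mathsf N_\Phi(e^{\eta} B)$. We apply Theorem~\ref{thm:equi} to the left side and let $\eta \to 0$.
\end{proof}

\begin{cor}\label{cor:closed}
If the pole condition holds and $X' \subsetneq X$ is closed, then $X' \cap \Xo$ has $o(B (\log B)^{\rho - 1})$ rational points of height at most $B$.
\end{cor}
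\begin{proof}
The set $X'(\A)$ is closed in $X(\A)$ and has $\tau$-measure $0$.
\end{proof}

It remains to verify the pole condition. The following lemma takes care of one kind of additive function for every $X$.

\begin{lem}\label{lem:weight}
An additive function of trivial weight satisfies the requirement of Definition~\ref{defn:pole}.
\end{lem}
\begin{proof}
It is a nonconstant regular function on $\Xo$, so it has a pole along some boundary component. Subtracting a constant does not remove the pole.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The last sentence of the theorem is part of Theorem~\ref{thm:count}. In case (b) the torus is trivial, so Lemma~\ref{lem:weight} gives the pole condition and Theorem~\ref{thm:count} applies.

Consider case (c), and suppose that an additive function $f$ of weight $\chi$ violates the pole condition. Then for each boundary component $D$ there is a constant $c_D$ such that $f - c_D \chi$ is regular along $D$. The form
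\[
df \wedge \dlog t_1 \wedge \dots \wedge \dlog t_r
\]
is nonzero, because $f$ is nonconstant on the fibers of $t$. It does not change when $f$ is replaced by $f - c_D \chi$. So it has logarithmic poles at the generic point of each $D$, and hence is a global section of the locally free sheaf of logarithmic $(r+1)$-forms. It is also exact on $\Xo$. This is impossible: by Deligne's theorem \cite[\S3.2]{Deligne}, on a smooth projective variety with a normal crossings boundary, the global logarithmic forms inject into the de Rham cohomology of the complement. So Theorem~\ref{thm:count} applies again.

In case (a), write $Y = Q \rtimes M$, where $Q$ is unipotent and $M$ is split reductive. Let $T$ be a split maximal torus of $M$, and let $V^+$, $V^-$ be the unipotent radicals of two opposite Borel subgroups containing $T$. Put $U = QV^- \times QV^+$. Let $(g_1, g_2) \in U$ act on $X$ by $x \mapsto g_1 x g_2^{-1}$, and let $T$ act by left translation. The orbit of $x_0 = 1$ under $U \rtimes T$ is the open cell $\Xo = Q V^- T V^+$. The stabilizer of $1$ is the diagonal copy of $Q$. We are thus in the setting of Convention~\ref{conv}.

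Let $f$ be an additive function of weight $\chi \neq 1$, associated with $\ell = (\ell_1, \ell_2)$. Since $T$ centralizes the second factor of $U$, we have $\ell_2 = 0$. Since $\ell$ vanishes on the diagonal copy of $Q$, we have $\ell_1(Q) = 0$. So $\chi = \beta^{-1}$ for a simple root $\beta$, and $\ell_1$ is a nonzero multiple of the coordinate on $V^-$ that belongs to $-\beta$. Let $D$ be the closure of the Bruhat cell $Q V^- T s_\beta V^+$. It is a boundary component, and the union of this cell with $\Xo$ is an open set containing the image of the root homomorphism $\mathrm{SL}_2 \fun M$ attached to $\beta$. If $f - c\chi$ had no pole along $D$, it would be regular on this open set, and so would pull back to a regular function on $\mathrm{SL}_2$. In terms of matrix entries, however, the pullback is
\[
c' \frac{g_{21}}{g_{11}} - \frac{c}{g_{11}^2}, \qquad c' \neq 0,
\]
which has a pole along $g_{11} = 0$ for every $c$. Together with Lemma~\ref{lem:weight}, this proves the pole condition. So \eqref{manin} holds for $\Xo$.

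Finally, $Y(F)$ is Zariski dense in $Y$, so finitely many translates $g\Xo$, $g \in Y(F)$, cover $Y$. Each of them is the dense orbit of a conjugate of $U \rtimes T$ and satisfies the pole condition. By Corollary~\ref{cor:closed}, applied to each translate, the points of $Y \smallsetminus \Xo$ make a negligible contribution. Hence \eqref{manin} holds for $Y$.
\end{proof}

\section{Some technicalities}\label{sec:tech}

\begin{lem}\label{lem:char}
Let $\chi$ be a character of $T(\A)/T(F)$. If $\chi \circ v_i \circ N_{F_i/F} = 1$ for all $i \in I$ then $\chi = 1$.
\end{lem}
\begin{proof}
Each $\chi \circ v_i$ has finite order, and the $v_i$ generate $X_*(T)$. So $\chi$ has finite order. Class field theory identifies it with an element of
\[
H^1(F, X^*(T) \otimes \Q/\Z) = H^2(F, X^*(T)).
\]
By Shapiro's lemma, the hypothesis says that this element dies in $H^2$ of the middle term of \eqref{pic}. It therefore comes from $H^1(F, \Pic X_{\overline F}) = 0$.
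\end{proof}

The next lemma uses Notation~\ref{nota:gamma}.

\begin{lem}\label{lem:ideals}
For $\Psi \in C_c(\Gamma)$, $w \in \Gamma$ and $L \in \R$, put
\[
J(w, L) = \int \Psi(\gamma + w - (0, L)) \, d\lambda(\gamma).
\]
Then $J(w, L) = O((1 + \max(L - h(w), 0))^{\rho - 1})$ uniformly in $w$ and $L$. For fixed $w$,
\[
\lim_{L \to \infty} L^{1 - \rho} J(w, L) = R \, \alpha(X) \int \Psi \, d\gamma.
\]
\end{lem}
\begin{proof}
The integral is a sum over tuples $(\ga_i)$ of ideals, with weights $\prod_i |\ga_i|^{-1}$. Put $l_i = \log |\ga_i|$. The real part of $\sum_i \gamma_i(\ga_i)$ is then $\Lambda(l)$. The tuples with $l$ in any unit cube have total weight $O(1)$. A tuple contributes only if $l$ is within bounded distance of a certain affine subspace of dimension $\rho - 1$ and, since $\kappa_i \geq 1$, only if $0 \leq l_i \leq L - h(w) + O(1)$ for all $i$. This gives the bound.

In view of the bound, it suffices to prove the limit when $\Psi$ is the product of a character $\chi$ of $\Gamma^1$ and a function $\Psi_1 \in C_c(X_*(T)_\R \times \R)$. Extend $\chi$ trivially to the real part and put $\chi_i = \chi \circ v_i \circ N_{F_i/F}$. This is an idele class character of $F_i$ that is trivial on the diagonal positive reals. By Hecke's theorem \cite[Ch.~XV]{Lang},
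\[
\sum_{|\ga| \leq z,\ (\ga, S) = 1} \chi_i(\ga) =
\begin{cases}
z \Res_1 \zeta^S_{F_i} + o(z), & \chi_i = 1, \\
o(z), & \chi_i \neq 1.
\end{cases}
\]
Divide $\R_{\geq 0}^I$ into cubes of side $\eta$. Consider the sum of $\prod_i \chi_i(\ga_i) |\ga_i|^{-1}$ over one cube, as $\min_i l_i \to \infty$. By partial summation it tends to $R \eta^{|I|}$ if $\chi = 1$. If $\chi \neq 1$ then some $\chi_i \neq 1$ by Lemma~\ref{lem:char}, and the sum tends to $0$.

There are $O_\eta(L^{\rho - 1})$ contributing cubes, and they lie near the polytope $LP$. Since $P$ has a point with all coordinates positive, only $o(L^{\rho - 1})$ of them have $\min_i l_i \leq \sqrt L$. Let $L \to \infty$ and then $\eta \to 0$. For $\chi \neq 1$ the limit is $0$. For $\chi = 1$ it is
\[
R \lim_{L \to \infty} L^{1 - \rho} \int_{\R_{\geq 0}^I} \Psi_1(\Lambda(l) + w' - (0, L)) \, dl = R \, \alpha(X) \int \Psi_1,
\]
where $w'$ is the real part of $w$.
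\end{proof}

Let $D$ be a boundary component over $\overline F$ and let $\mathcal N$ be the total space of its normal bundle over a smooth open part of $D$. A rational function $g$ on $X$ of order $e$ along $D$ has an \emph{initial form} $\ini(g)$, which is a rational function on $\mathcal N$. If $y$ is a local equation of $D$ and $w$ is the corresponding fiber coordinate, then $\ini(g) = w^e (g/y^e)|_D$. The torus $T$ preserves $D$ and acts birationally on $\mathcal N$, and taking initial forms commutes with this action.

\begin{lem}\label{lem:initial}
Assume the pole condition and let $f$ be an additive function. There are a boundary component $D$ over $\overline F$ and a function $f_0 \in \overline F[T]$ such that $g = f - f_0(t)$ has a pole along $D$ and $\ini(t_1), \ldots, \ini(t_r), \ini(g)$ are algebraically independent over $\overline F$.
\end{lem}
\begin{proof}
Write $f = \sum_\chi f_\chi$ as a sum of additive functions of distinct weights. Let $D$ be the component that the pole condition provides for one of them. Each $f_\chi / \chi$ is nonconstant. If it is regular along $D$ with constant restriction, let $c_\chi$ be this constant; otherwise let $c_\chi = 0$. Put $g_\chi = f_\chi - c_\chi \chi$. In either case $h_\chi = \ini(g_\chi) / \ini(\chi)$ is a nonconstant $T$-invariant rational function on $\mathcal N$.

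Let $g = \sum_\chi g_\chi$. The initial forms $\ini(g_\chi)$ have distinct weights, so they do not cancel. Hence $\ord_D g = \min_\chi \ord_D g_\chi < 0$, and
\[
\ini(g) = \sum \ini(\chi) h_\chi,
\]
summed over those $\chi$ that attain the minimum. The rational map $(\ini(t_j))_j$ from $\mathcal N$ to $T$ is equivariant. So $\mathcal N$ is equivariantly birational to $T \times \mathcal N'$ with $\mathcal N'$ irreducible, and the $h_\chi$ are nonconstant functions on $\mathcal N'$. By the linear independence of characters, $\ini(g)$ is nonconstant on the general fiber $\{s\} \times \mathcal N'$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:coeff}
Let $V$ be a unipotent $F$-group with center $Z \cong \Ga$. Let $\phi \in L^2([V])$ have norm at most $1$, be invariant under $K_\gp = V(\OO_\gp)$ for almost all $\gp$, and satisfy $\phi(zg) = \psi(\xi z) \phi(g)$ for $z \in Z(\A)$, where $\xi \in F^\times$. Put $\pi(g) \phi = \phi(g^{-1} \cdot)$ and $c(g) = \langle \pi(g) \phi, \phi \rangle$. Then
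\[
\sup \{ |c(g)| : g \in V(F_\gp) \smallsetminus K_\gp Z(F_\gp) \} \fun 0 \quad \text{as } q \to \infty.
\]
\end{lem}
\begin{proof}
Let $1 = Z_0 \subset Z_1 = Z \subset Z_2 \subset \cdots$ be the upper central series, with Lie algebras $\mathfrak z_j$. For $j \geq 2$ the bracket defines an injection
\[
\mathfrak z_j / \mathfrak z_{j-1} \fun \Hom(\Lie V, \mathfrak z_{j-1} / \mathfrak z_{j-2}).
\]
We discard finitely many primes so that these maps stay injective modulo $\gp$, the group $K_\gp$ is the exponential of the integral Lie algebra, $\xi$ is a unit, and \eqref{disc} holds. Let $\delta_j$ be the supremum of $|c|$ on $K_\gp Z_j(F_\gp) \smallsetminus K_\gp Z_{j-1}(F_\gp)$. It suffices to show that
\[
\delta_2 = 0, \qquad \delta_j^2 \leq q^{-1} + \delta_{j-1} \quad (j \geq 3).
\]

The function $c$ is bi-invariant under $K_\gp$. So we may take $g \in Z_j(F_\gp)$ with nonintegral image in $Z_j / Z_{j-1}$. Choose an integral $\theta \in \Lie V$ such that $[\log g, \theta]$ is nonintegral modulo $\mathfrak z_{j-2}$, and put $k_s = \exp(s\theta)$ for $s \in \OO_\gp$. The vector $\pi(g) \phi$ is fixed by the compact group $\{g k_s g^{-1}\}$. If $e$ is the orthogonal projection onto the vectors fixed by this group, then
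\[
|c(g)|^2 \leq \| e \phi \|_2^2 = \int_{\OO_\gp} c(g k_s g^{-1}) \, ds = \int_{\OO_\gp} c(k_s^{-1} g k_s g^{-1}) \, ds.
\]
The commutator $k_s^{-1} g k_s g^{-1}$ lies in $Z_{j-1}$, and its image in $Z_{j-1}/Z_{j-2}$ is $s [\log g, \theta]$. If $j = 2$, the last integral vanishes by \eqref{disc}. If $j \geq 3$, the integrand has absolute value at most $\delta_{j-1}$ when $s$ is a unit, and the nonunits have measure $q^{-1}$.
\end{proof}

\end{document}
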